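\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\ren}{\R^{N}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\e}{\varepsilon}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nowhere regular stationary sets]
{Nowhere regular stationary sets for anisotropic fractional perimeters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the regularity of the sets $E\subset\ren$ that satisfy
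$$
\delta P_K(E)[X]=\lambda\int_E\dive X\,dx\qquad\hbox{for all }X\in C_c^\infty(\ren;\ren),
$$
where $\delta P_K$ is the first variation of the nonlocal perimeter with kernel
$K(z)=a(z/|z|)|z|^{-N-s}$. For every $N\ge2$ and $s\in(0,1)$ we give a positive, even, real
analytic function $a$ with the following properties.
\begin{enumerate}
\item For $\lambda=0$ there are solutions whose boundary is a whole slab. The slab can be
arbitrarily thin, and the solution arbitrarily close in energy to a half-space or to the empty
set. Moreover, every measurable set is an $L^1_{loc}$ limit of solutions.
\item There are bounded solutions with $\lambda>0$, that is, critical points of the isoperimetric
problem, whose boundary is a solid cube.
\end{enumerate}
Hence improvement of flatness, regularity of Allard type, density estimates and compactness all fail
for stationary sets of smooth, uniformly elliptic fractional perimeters.
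\end{abstract}

\maketitle

\section{Introduction and setting of the problem}

Let $N\ge 2$ and $s\in(0,1)$. We are interested in the measurable sets $E\subset\ren$ for which
\begin{equation}\label{prob}
\delta P_K(E)[X]=\lambda\int_E\dive X\,dx\qquad\hbox{for all }X\in C_c^\infty(\ren;\ren),
\end{equation}
where $\lambda\in\R$ and
\begin{equation}\label{kernel}
K(z)=\frac{a(z/|z|)}{|z|^{N+s}},\qquad a\in C^\infty(\mathbb S^{N-1}),\quad a>0,\quad a(-\omega)=a(\omega).
\end{equation}
Here the $K$-perimeter of $E$ in a ball $B$ is
$$
P_K(E;B):=\frac12\iint_{\R^{2N}\setminus(B^c\times B^c)}|\chi_E(x)-\chi_E(y)|\,K(x-y)\,dx\,dy,
$$
and it is assumed to be finite for every $B$. If $X$ is supported in $B$ and $\phi_t$ is its flow, then
$\delta P_K(E)[X]$ is the derivative of $P_K(\phi_t(E);B)$ at $t=0$. Problem \eqref{prob} is the
variational form of the equation of constant nonlocal mean curvature. Its solutions with $\lambda=0$
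are called \emph{stationary}.

The isotropic case $a\equiv1$ was introduced by Caffarelli, Roquejoffre and Savin \cite{CRS}, who proved
partial regularity of minimizers. Stationary sets were studied by Millot, Sire and Wang \cite{MSW}. They
showed that a stationary set is essentially open, that its boundary has Minkowski dimension $N-1$, and that
$\chi_E\in W^{\sigma,1}_{loc}$ for all $\sigma<1$. They also showed that stationary sets with bounded
perimeter are compact in the energy space. Very recently, an improvement of flatness theorem for stationary
sets was obtained in \cite{IF}, together with a regularity criterion in terms of the density in one ball,
as in Allard's theorem \cite{All1}. The theory makes essential use of a monotonicity formula, which is not
available for general kernels.

For the kernels \eqref{kernel} there are positive results under other notions of solution. Stable sets have
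locally finite classical perimeter, by the work of Cinti, Serra and Valdinoci \cite{CSV}, and
Kwa\'snicki and Thompson \cite{KT} proved universal density estimates for viscosity solutions. The question is
therefore whether stationarity alone gives some regularity when the kernel is smooth and uniformly
elliptic. This is the nonlocal version of the anisotropic Allard problem (see \cite{All2} and the lectures
\cite{DR}), and as far as we know it has not been answered.

Our first goal is to show that the answer is negative, for every $N\ge2$ and every $s\in(0,1)$.
Consider the finite set $\mathcal R:=\{\pm e_i\}\cup\{\pm e_i\pm e_j:\ i\neq j\}$ and
\begin{equation}\label{example}
a(\omega)=\sum_{\rho\in\mathcal R}|\rho|^s\exp\Big(k\,\frac{\rho\cdot\omega}{|\rho|}\Big),
\end{equation}
with $k$ large depending on $N$ and $s$. For each $\e>0$ we find a set $E$, stationary in $\ren$, such that
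$$
\{x_N<-\e\}\subset E\subset\{x_N<\e\},\qquad P_K(E;B_1)\le P_K(\{x_N<0\};B_1)+\e,
$$
and such that $\chi_E\notin W^{\sigma,1}(B)$ for every $\sigma>s$ and every ball $B\subset\{|x_N|<\e\}$. We also
obtain nontrivial stationary sets contained in a slab, and we prove that stationary sets are dense in
$L^1_{loc}$ among all measurable sets. See Theorem \ref{main} and Corollary \ref{cor}.

Our second goal concerns the isoperimetric problem. In the local case, the critical points are finite unions
of balls \cite{DM}, and of Wulff shapes for smooth elliptic anisotropies, under a mild condition on the
boundary \cite{DKS}. For the isotropic fractional perimeter, smooth bounded critical points are balls
\cite{CFSW,CFMN}. For the kernel given by \eqref{example} there is no such rigidity for solutions of
\eqref{prob}. We prove in Theorem \ref{volume} that every measurable set which fills more than half of a cube,
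and is contained in it, is an $L^1$ limit of bounded critical points.

The proof is by convex integration. We use laminates as in M\"uller and \v Sver\'ak \cite{MS}, the successive
cancellation of a stress error as in De Lellis and Sz\'ekelyhidi \cite{DS}, and building blocks that are
concentrated on thin sets, as in \cite{DaS,MoS}. Convex integration was first considered for stationary
points of anisotropic area functionals in \cite{DDKT}; see also \cite{HT}. The main new point here is
the source of the building blocks. Stripes and checkerboards are exact solutions of \eqref{prob}, and for
suitable kernels a fine mixture of the two has a \emph{singular} mean stress. A thin layer filled with this
mixture exerts a force only along its rim, up to a small error. Such layers have arbitrarily small volume,
and we show that they can cancel the first variation of any polyhedral set.

The plan is the following. Section \ref{tools} introduces the stress tensor of a set and contains two lemmas
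on divergence free matrix fields.

In Section \ref{periodic} we compute the mean stress of stripes and checkerboards, and we show that their singular
mixtures generate a cone which is almost a half-space. This is the only place where the kernel has to be chosen.

In Section \ref{layers} we insert thin layers in a given set in order to make its first variation small.

The last section contains the iteration and the main results.

\section{Functional framework and auxiliary tools}\label{tools}

Sets are identified up to null sets. We denote by $\partial E$ the closed set of points $x$ such that
$0<|E\cap B_r(x)|<|B_r(x)|$ for all $r>0$. For matrices we write $A:B=\sum A_{ij}B_{ij}$, $|A|^2=A:A$ and
$(\xi\otimes\zeta)_{ij}=\xi_i\zeta_j$. Moreover, $(DX)_{ij}=\partial_jX_i$, and the divergence of a matrix field is
taken row by row. The $r$-neighborhood of a set $\Gamma$ is $\mathcal N_r(\Gamma)$. If $f$ is periodic with
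respect to a lattice of rank $N$, its mean is $\mean f$.

For $\sigma>0$ and a bounded open set $U$ let
$$
J_\sigma(E;U):=\int_U\int_U\frac{|\chi_E(x)-\chi_E(y)|}{|x-y|^{N+\sigma}}\,dx\,dy .
$$

\begin{Definition}
A set $E$ is \emph{nowhere regular} in an open set $U$ if $J_\sigma(E;B)=\infty$ for every ball $B\subset U$ and
every $\sigma>s$.
\end{Definition}

In that case $\overline U\subset\partial E$, and $E$ has infinite classical perimeter in every ball $B\subset U$.

For a bounded function $v$ we put
$$
\D v(x):=\int_{\ren}\frac{|v(x+z)-v(x)|}{|z|^{N+s}}\,dz .
$$
Then $E$ has locally finite $K$-perimeter if and only if $\D\chi_E\in L^1_{loc}$. We will often use that
\begin{equation}\label{local}
\D v(x)\le Cr^{-s}\qquad\hbox{if }|v|\le1\hbox{ and }v\hbox{ is constant in }B_r(x).
\end{equation}
The \emph{stress tensor} of $E$ is defined by
\begin{equation*}
\begin{split}
T_E(x):={}&\Big(\int_{\ren}|\chi_E(x+z)-\chi_E(x)|K(z)\,dz\Big)I\\
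&+\frac12\int_0^1\!\!\int_{\ren}|\chi_E(x+(1-\tau)z)-\chi_E(x-\tau z)|\,\nabla K(z)\otimes z\,dz\,d\tau .
\end{split}
\end{equation*}
This is the classical way of writing a pair interaction in divergence form, due to Irving and Kirkwood \cite{IK}.

\begin{Lemma}\label{stress}
Let $E$ and $F$ have locally finite $K$-perimeter. Then
\begin{equation}\label{diff}
|T_E|\le C\,\D\chi_E,\qquad |T_E-T_F|\le C\,\D(\chi_E-\chi_F)\qquad\hbox{a.e.},
\end{equation}
with $C=C(K)$. Moreover, $T_{\ell E}(x)=\ell^{-s}T_E(x/\ell)$ for $\ell>0$, and
\begin{equation}\label{first}
\delta P_K(E)[X]=\int_{\ren}T_E:DX\,dx\qquad\hbox{for all }X\in C_c^\infty(\ren;\ren).
\end{equation}
\end{Lemma}

\begin{proof}
Let $v=\chi_E-\chi_F$. For all points $x,y,y'$,
$$
\big||\chi_E(y)-\chi_E(y')|-|\chi_F(y)-\chi_F(y')|\big|\le|v(y)-v(x)|+|v(y')-v(x)| .
$$
Also $K(z)+|z||\nabla K(z)|\le C|z|^{-N-s}$ and $\int|v(x+\tau z)-v(x)||z|^{-N-s}dz=|\tau|^s\D v(x)$.
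With $F=\emptyset$ this shows that the integrals defining $T_E$ converge absolutely a.e., and then
\eqref{diff} follows. The scaling is immediate.

We change variables in $P_K(\phi_t(E);B)$ and differentiate by dominated convergence. This gives
\begin{equation}\label{double}
\begin{split}
\delta P_K(E)[X]=\frac12\iint|\chi_E(x)-\chi_E(y)|\Big[&K(x-y)\big(\dive X(x)+\dive X(y)\big)\\
&+\nabla K(x-y)\cdot\big(X(x)-X(y)\big)\Big]dx\,dy .
\end{split}
\end{equation}
Now write $z=x-y$ and $X(x)-X(y)=\int_0^1DX(y+\tau z)z\,d\tau$. Fubini's theorem yields \eqref{first}.
\end{proof}

Our exact solutions come from symmetry.

\begin{Lemma}\label{reflection}
Assume that $\partial G$ is a locally finite union of hyperplanes. Assume also that for each $x\in\partial G$
there is an orthogonal matrix $O$ such that $K\circ O=K$ and the map $y\mapsto x+O(y-x)$ exchanges $G$ and $G^c$.
Then $G$ is stationary.
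\end{Lemma}

\begin{proof}
Let $K_j(z)=K(z)(\psi(z/j)-\psi(jz))$, where $\psi\in C_c^\infty(B_2)$ is radial and equal to $1$ in $B_1$. By the
divergence theorem, the integral \eqref{double} for $G$, with $K_j$ in place of $K$, is equal to
$$
\int_{\partial G}\big(K_j*(\chi_{G^c}-\chi_G)\big)\,X\cdot\nu_G\,d\mathcal H^{N-1}.
$$
The convolution vanishes on $\partial G$ by hypothesis. We let $j\to\infty$, using dominated convergence.
\end{proof}

From now on we fix exponents $p$ and $q$, depending only on $N$ and $s$, with
\begin{equation}\label{exponent}
1<p<\min\Big\{\frac{2}{1+s},\frac N{N-1}\Big\},\qquad q=\frac p{p-1}.
\end{equation}
Notice that $q>N$, $sp<1$ and $p<\frac{1+s}{2s}$. By \eqref{local}, $\D\chi_E\in L^p_{loc}$ whenever $\partial E$ is locally
contained in finitely many smooth hypersurfaces.

The next lemma estimates the error made by cutting a rapidly oscillating divergence free field.

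\begin{Lemma}\label{cut}
Let $V\in L^p_{loc}(\ren;\R^{N\times N})$ be periodic with respect to a lattice of rank $N$, with $\dive V=0$. There is
$C=C(V,p)$ such that, for every bounded open set $U$, every $\ell>0$ and every smooth field $X$,
$$
\Big|\int_U\big(V(x/\ell)-\mean V\big):DX\,dx\Big|\le C\,|\mathcal N_{C\ell}(\partial U)|^{1/p}\,\|DX\|_{L^q(U)} .
$$
\end{Lemma}

\begin{proof}
We can assume $\mean V=0$. Let $u\in W^{2,p}_{loc}$ be a periodic solution of $\Delta u=V$. Then $\dive u$ is harmonic and
periodic with zero mean, so it vanishes. Hence $\Psi_{ijk}:=\partial_ku_{ij}-\partial_ju_{ik}$ satisfies
$\sum_k\partial_k\Psi_{ijk}=V_{ij}$. Let $\psi=\min\{1,\dist(\cdot,U^c)/\ell\}$ and
$$
W_{ij}(x):=\sum_k\partial_k\big(\ell\,\psi(x)\,\Psi_{ijk}(x/\ell)\big).
$$
Since $\Psi_{ijk}$ is antisymmetric in $j,k$, we have $\int W:DX\,dx=0$. The difference $\chi_UV(\cdot/\ell)-W$ vanishes a.e.\ outside
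$U\cap\mathcal N_{2\ell}(\partial U)$, and it is bounded by $C(|V|+|\Psi|)(\cdot/\ell)$. The period cells of this function that meet
$\mathcal N_{2\ell}(\partial U)$ lie in $\mathcal N_{C\ell}(\partial U)$. H\"older's inequality concludes the proof.
\end{proof}

Let $Q:=(-\frac12,\frac12)^N$. We recall Bogovski\u\i's theorem (see \cite{Bog} or \cite[Section III.3]{Gal}): there is a bounded linear operator
$$
\mathcal B:\Big\{g\in L^p(Q):\int_Qg=0\Big\}\to W^{1,p}_0(Q;\ren)\qquad\hbox{with}\qquad\dive\mathcal Bg=g .
$$
We use it to cancel a given stress by another one with values in the closed convex cone
$$
\mathcal C_\gamma:=\{S\in\R^{N\times N}:\ \tr S\ge\gamma|S|\}.
$$

\begin{Lemma}\label{positive}
There are $\gamma>0$ and $C>0$, depending only on $N$ and $p$, with the following property. Let
$R,\Theta\in L^p(Q;\R^{N\times N})$ satisfy $\int_Q\tr\Theta=1$ and $\|\Theta\|_{L^p}\le2$. Then there are $S\in L^p(Q;\mathcal C_\gamma)$ and
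$c\in\R$ such that $\|S\|_{L^p}+|c|\le C\|R\|_{L^p}$ and
$$
\int_Q(R+S-c\,\Theta):DX\,dx=0\qquad\hbox{for all }X\in C^\infty(\overline Q;\ren).
$$
\end{Lemma}

\begin{proof}
For $g\in L^p(Q)$ let $\bar g=\int_Qg$, $\Phi=\mathcal B(g-\bar g\tr\Theta)$ and
$$
\mathcal Ag:=\bar g\,\Theta+\frac1{N-1}\big((\dive\Phi)I-(D\Phi)^T\big).
$$
Then $\tr\mathcal Ag=g$, and $\|\mathcal Ag\|_{L^p}\le C_0\|g\|_{L^p}$ with $C_0=C_0(N,p)$. Integration by parts gives
$\int_Q(\mathcal Ag-\bar g\Theta):DX\,dx=0$. Take $\gamma=1/(2C_0)$. The map
$$
S\longmapsto-R+\mathcal A\big(\gamma|S|+\tr R\big)
$$
is a contraction of $L^p(Q;\R^{N\times N})$. Its fixed point satisfies $\tr S=\gamma|S|$ and $\|S\|_{L^p}\le C\|R\|_{L^p}$. The
lemma follows with $c=\int_Q(\gamma|S|+\tr R)$.
\end{proof}

In the rest of the paper $\gamma$ is this constant. It is important that it does not depend on the kernel.

\section{Periodic solutions and singular mean stresses}\label{periodic}

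\begin{Definition}\label{pattern}
A \emph{pattern} is a stationary set $G\ne\emptyset,\ren$ which is periodic with respect to a lattice of rank $N$ and
satisfies $\D\chi_G\in L^p_{loc}$. A matrix $M$ is a \emph{layer matrix} if there are patterns $G_1,G_2$, a number
$\theta\in(0,1)$ and unit vectors $n,\nu$ such that
\begin{equation}\label{layermatrix}
M=\theta\mean{T_{G_1}}+(1-\theta)\mean{T_{G_2}},\qquad\big(\mean{T_{G_1}}-\mean{T_{G_2}}\big)n=0,\qquad M\nu=0 .
\end{equation}
\end{Definition}

By scaling, a positive multiple of the mean stress of a pattern is again the mean stress of a pattern.
Thus positive multiples of layer matrices are layer matrices.

The symbol of $K$ is
$$
m(\xi):=\int_{\ren}(1-\cos\xi\cdot z)K(z)\,dz=c_s\int_{\mathbb S^{N-1}}|\xi\cdot\omega|^sa(\omega)\,d\omega,
$$
where $c_s>0$. We compare it with
$$
m_0(\xi):=\sum_{\rho\in\mathcal R}|\rho\cdot\xi|^s ,
$$
which has cusps along the hyperplanes $\rho^\perp$. The result of this section reads as follows.

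\begin{Theorem}\label{cone}
There is $\kappa=\kappa(N,s)>0$ with the following property. Let $K$ be as in \eqref{kernel}, and assume that
\begin{equation}\label{H}
\begin{gathered}
K\hbox{ is invariant under permutations and sign changes of the coordinates,}\\
|m(\xi)-m_0(\xi)|\le\kappa|\xi|^s\quad\hbox{for all }\xi\in\ren .
\end{gathered}
\end{equation}
Then there is a finite set $\mathcal M$ of layer matrices, all with positive trace, such that every matrix in
$\mathcal C_\gamma$ is a linear combination of elements of $\mathcal M$ with nonnegative coefficients.
\end{Theorem}

\begin{remark}\label{explicit}
Divide the function \eqref{example} by $c_s\int_{\mathbb S^{N-1}}e^{k\omega_1}d\omega$. Then $c_sa\,d\omega$ converges weakly to
$\sum_\rho|\rho|^s\delta_{\rho/|\rho|}$ as $k\to\infty$, so $m\to m_0$ uniformly on the unit sphere. Hence \eqref{H} holds for large $k$.
A constant factor in $K$ only rescales $\lambda$ in \eqref{prob}.
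\end{remark}

We first express the mean stress in terms of the symbol.

\begin{Lemma}\label{fourier}
Let $G$ be a pattern, with Fourier series $\chi_G=\sum_\xi c_\xi e^{i\xi\cdot x}$. Then
$$
\mean{T_G}=\sum_{\xi\ne0}|c_\xi|^2\big(m(\xi)I-\xi\otimes\nabla m(\xi)\big).
$$
In particular $\tr\mean{T_G}=(N-s)\sum|c_\xi|^2m(\xi)>0$.
\end{Lemma}

\begin{proof}
For an invertible matrix $A$,
$$
m(A^T\xi)=|\det A|^{-1}\int_{\ren}(1-\cos\xi\cdot z)K(A^{-1}z)\,dz .
$$
Thus $m$ is smooth away from the origin, and differentiating at $A=I$ we get
$$
\int_{\ren}(1-\cos\xi\cdot z)\,\nabla K(z)\otimes z\,dz=-m(\xi)I-\xi\otimes\nabla m(\xi).
$$
By Parseval's identity, the mean of $|\chi_G(\cdot+z)-\chi_G|=|\chi_G(\cdot+z)-\chi_G|^2$ is $2\sum|c_\xi|^2(1-\cos\xi\cdot z)$. Therefore
$$
\mean{T_G}=\sum_{\xi\neq0}|c_\xi|^2\int_{\ren}(1-\cos\xi\cdot z)\big(2K(z)I+\nabla K(z)\otimes z\big)dz,
$$
where Fubini's theorem applies because $\mean{\D\chi_G}<\infty$. This proves the formula. For the trace we use
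$\xi\cdot\nabla m(\xi)=s\,m(\xi)$.
\end{proof}

In the next two lemmas $\{K_k\}_{k\ge1}$ is a sequence of kernels \eqref{kernel} with the symmetries in \eqref{H}, whose
symbols $m_k$ converge to $m_0$ uniformly on the unit sphere. We fix $i\neq j$ and let $P$ be the plane spanned by $e_i$ and
$e_j$. By symmetry, $\nabla m_k(\xi)\in P$ for $\xi\in P\setminus\{0\}$.

\begin{Lemma}[Stripes]\label{stripes}
Let $\xi,\zeta\in P$ be orthonormal, with $\zeta$ parallel to an element of $\mathcal R$. Then there are patterns for $K_k$
whose mean stresses $A_k$ map $P$ into $P$ and satisfy
$$
\det(A_k|_P)>0,\qquad A_k\to-\xi\otimes\zeta\quad\hbox{as }k\to\infty .
$$
\end{Lemma}

\begin{proof}
Some $\rho\in\mathcal R$ satisfies $\rho\cdot\xi=0$ and $\rho\cdot\zeta\ne0$. Hence $m_0(\xi+t\zeta)-m_0(\xi)\ge ct^s-Ct$ for small $t>0$, with $c>0$.
If $t_k\downarrow0$ slowly enough, it follows that $(m_k(\xi+t_k\zeta)-m_k(\xi))/t_k\to\infty$. The mean value theorem
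gives $\xi_k\in P$ with $\xi_k\to\xi$ and $\zeta\cdot\nabla m_k(\xi_k)\to\infty$. Since $\xi_k\cdot\nabla m_k(\xi_k)=s\,m_k(\xi_k)$ is
bounded, $\nabla m_k(\xi_k)/|\nabla m_k(\xi_k)|\to\zeta$.

The set $\{\sin(\xi_k\cdot x)>0\}$ is a pattern, by Lemma \ref{reflection} with $O=-I$. Its frequencies are multiples of
$\xi_k$. By Lemma \ref{fourier} and homogeneity, a dilation of it has mean stress
$$
A_k=\frac{m_k(\xi_k)I-\xi_k\otimes\nabla m_k(\xi_k)}{|\nabla m_k(\xi_k)|}.
$$
These matrices converge to $-\xi\otimes\zeta$, and $\det(A_k|_P)=(1-s)m_k(\xi_k)^2/|\nabla m_k(\xi_k)|^2>0$.
\end{proof}

\begin{Lemma}[Checkerboards]\label{checker}
For large $k$ there is a pattern for $K_k$ whose mean stress $A_k'$ is diagonal, bounded independently of $k$, and satisfies
$$
(A_k')_{ii}=-1,\qquad\beta_k:=(A_k')_{jj}\ge1 .
$$
\end{Lemma}

\begin{proof}
For $\alpha>0$ the set $G_\alpha=\{\sin(\alpha x_i)\sin(x_j)>0\}$ is a pattern, by Lemma \ref{reflection} applied with
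the coordinate reflections. Its nonzero frequencies are $h\alpha e_i+le_j$ with $h,l$ odd integers, and the squared moduli of the
coefficients are proportional to $(hl)^{-2}$. For $k\ge0$ define
$$
f_k(\alpha):=\sum_{h,l\text{ odd}}\frac{m_k(h\alpha e_i+le_j)}{h^2l^2}.
$$
Since $s<1$, $f_k\to f_0$ locally uniformly, and for $k\ge1$ the series can be differentiated term by term. By Lemma
\ref{fourier} and the symmetries of $m_k$, the matrix $\mean{T_{G_\alpha}}$ is diagonal. Up to a positive factor, its entries in
the positions $(i,i)$ and $(j,j)$ are
\begin{equation}\label{entries}
-(\alpha f_k'-f_k)\qquad\hbox{and}\qquad(\alpha f_k'-f_k)+(2-s)f_k ,
\end{equation}
and the other diagonal entries are equal to $f_k$.

We have $|m_0(\xi)-m_0(\xi')|\le C|\xi-\xi'|^s$. Thus, by dominated convergence,
$$
\lim_{\alpha\downarrow1}\frac{f_0(\alpha)-f_0(1)}{(\alpha-1)^s}
=\sum_{h,l\text{ odd}}\frac1{h^2l^2}\sum_{\substack{\rho\in\mathcal R\\ h\rho_i+l\rho_j=0}}|h\rho_i|^s .
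$$
The term with $h=l=1$ and $\rho=e_i-e_j$ shows that the limit is positive. Hence $f_0(\alpha_0)/\alpha_0>f_0(1)$ for some $\alpha_0>1$.
We apply the mean value theorem to $f_k(\alpha)/\alpha$. For large $k$ we obtain $\alpha_k\in(1,\alpha_0)$ with
$$
\alpha_kf_k'(\alpha_k)-f_k(\alpha_k)\ge c_0,
$$
where $c_0>0$ does not depend on $k$. Dividing the matrix described in \eqref{entries} by the left hand side, we get $A_k'$.
\end{proof}

We now mix the two kinds of patterns.

\begin{proof}[Proof of Theorem \ref{cone}]
It is enough to prove the conclusion for large $k$ along any sequence $K_k$ as above. Let $\mathcal L$ be the finite set of matrices
$$
\pm e_i\otimes e_j,\qquad\pm\tfrac12(e_i+e_j)\otimes(e_i-e_j),\qquad i\ne j .
$$

\textit{Claim.} For each $L\in\mathcal L$ there are layer matrices $M_L$ for $K_k$, with positive trace, such that $M_L\to L$ as $k\to\infty$.

Let $P$ be the coordinate plane associated with $L$. Take $A_k\to L$ from Lemma \ref{stripes} and $A_k'$ from Lemma \ref{checker}. Then
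$$
\det\big((A_k+tA_k')|_P\big)=\det(A_k|_P)+\mu_kt-\beta_kt^2,\qquad\mu_k=\beta_k(A_k)_{ii}-(A_k)_{jj}.
$$
If we exchange $x_i$ and $x_j$ in the checkerboard, the same formula holds with $\mu_k$ replaced by
$\mu_k'=\beta_k(A_k)_{jj}-(A_k)_{ii}$. Since
$$
\mu_k+\mu_k'=(\beta_k-1)\tr(A_k|_P)\to0,
$$
we can assume that $\limsup\mu_k\le0$.

The polynomial has two roots $-t_k^-<0<t_k^+$. Moreover $t_k^+\to0$, because $\det(A_k|_P)\to0$ and $\beta_k\ge1$. So
both $A_k-t_k^-A_k'$ and $M_L:=A_k+t_k^+A_k'$ are singular, and $M_L\to L$. With $\theta=t_k^-/(t_k^-+t_k^+)$ we have
$$
\theta M_L=\theta A_k+(1-\theta)\,t_k^-A_k' .
$$
Hence $M_L$ is a layer matrix. Its trace is positive by Lemma \ref{fourier}, and the claim is proved.

Let $\mathcal M=\{M_L:L\in\mathcal L\}$ and $\eta_k=\max_L|M_L-L|$. The set $\mathcal L$ is symmetric and spans the space of traceless matrices. Thus there
is $c_N>0$ such that for every traceless $Y_0$ some $L\in\mathcal L$ satisfies $Y_0:L\le-c_N|Y_0|$. Suppose that
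$Y=yI+Y_0$ satisfies $Y:M\ge0$ for all $M\in\mathcal M$. For this choice of $L$,
$$
0\le y\tr M_L-(c_N-\eta_k)|Y_0|,\qquad 0<\tr M_L\le\sqrt N\,\eta_k .
$$
For large $k$ we deduce that $y\ge0$ and $|Y_0|\le\gamma y$. Then $Y:S\ge y(\tr S-\gamma|S|)\ge0$ for all $S\in\mathcal C_\gamma$.
By Farkas' lemma, $\mathcal C_\gamma$ is contained in the convex cone generated by $\mathcal M$.
\end{proof}

\section{Thin layers and reduction of the first variation}\label{layers}

From here on $K$ is a fixed kernel that satisfies \eqref{H}. For each $M\in\mathcal M$ we fix $G_1,G_2,\theta,n,\nu$ as in
\eqref{layermatrix}. We treat two cases at the same time.
\begin{itemize}
\item[(P)] \emph{The periodic case.} Here $\M=(\R/\Z)^{N-1}\times\R$ and $\Omega=\{x\in\M:|x_N|<\frac12\}$. Sets and functions on
$\M$ are identified with their periodic lifts, and $T_E$ and $\D v$ are computed in $\ren$. The cube $Q$ is
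a subset of full measure of $\Omega$.
\item[(V)] \emph{The volume constrained case.} Here $\M=\ren$ and $\Omega=Q$.
\end{itemize}
Volumes and $L^p$ norms are taken in $\M$. For a linear functional $F$ on $C_c^\infty(\M;\ren)$ we define
$$
\|F\|_*:=\sup\big\{|F(X)|:\ \|DX\|_{L^q(\Omega)}\le1\big\}.
$$

\begin{Definition}
A pair $(E,\lambda)$ is \emph{admissible} if $\D\chi_E\in L^p_{loc}(\M)$ and $\partial E$ is a compact subset of $\Omega$. In case (P) we also
require $\lambda=0$. In case (V) we also require $E\subset Q$ and $|E|>\frac12$. The \emph{defect} of the pair is
$$
F_{E,\lambda}(X):=\int_{\M}(T_E-\lambda\chi_EI):DX\,dx .
$$
\end{Definition}

The defect can be made as small as we wish by a change of arbitrarily small volume, at an energy cost proportional to the initial defect.

\begin{Theorem}\label{step}
There is $C_1=C_1(K)$ with the following property. Let $(E,\lambda)$ be admissible, let $B\subset Q$ be a ball, and let
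$\sigma\in(s,1)$, $\eta>0$ and $\Lambda>0$. Then there is an admissible pair $(E',\lambda')$, with $E'=E$ outside $\Omega$, such that
$$
\|F_{E',\lambda'}\|_*\le\eta,\qquad|E'\triangle E|\le\eta,\qquad J_\sigma(E';B)>\Lambda,
$$
and
$$
\|\D(\chi_{E'}-\chi_E)\|_{L^1}+|\lambda'-\lambda|\le C_1\|F_{E,\lambda}\|_*+\eta .
$$
\end{Theorem}

We need some elementary facts on the norm $\|\cdot\|_*$. Call a distribution $F$ \emph{balanced} if it has compact support
in $\Omega$ and vanishes on the fields that are constant in $\Omega$.

\begin{Lemma}\label{norm}
\leavevmode
\begin{enumerate}
\item[(i)] If $F$ is balanced and $|F(X)|\le\eta\|DX\|_{L^q(\M)}$ for all $X$ supported in $\mathcal N_1(\Omega)$, then
$\|F\|_*\le C(N,q)\,\eta$.
\item[(ii)] The defect of an admissible pair is balanced, and $\|F_{E,\lambda}\|_*<\infty$.
\item[(iii)] Let $F_k(X)=\int X\cdot d\mu_k$ be balanced, where the vector measures $\mu_k$ have bounded total variation and are
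supported in a fixed compact subset of $Q$. If $F_k(X)\to0$ for every smooth $X$, then $\|F_k\|_*\to0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $\bar X$ be the mean of $X$ in $\Omega$. By the Poincar\'e inequality, $(X-\bar X)|_\Omega$ has an extension $\tilde X$, compactly
supported in $\mathcal N_1(\Omega)$, with $\|D\tilde X\|_{L^q(\M)}\le C\|DX\|_{L^q(\Omega)}$. We apply the hypothesis to
mollifications of $\tilde X$, which converge smoothly to $X-\bar X$ near the support of $F$.

(ii) A flow supported in a ball disjoint from $\partial E$ leaves $E$ unchanged. So $F_{E,\lambda}$ is supported in $\partial E$. In particular it
takes the same value on all the fields that are equal to a given vector $e$ in $\Omega$. Choose such a field with $DX$ supported
where $r\le\dist(x,\Omega)\le2r$ and $|DX|\le C/r$. There $|T_E|\le Cr^{-s}$ in case (P) and $|T_E|\le Cr^{-N-s}$ in case (V).
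Letting $r\to\infty$ we see that the value is zero. The norm is finite by (i), since $T_E\in L^p_{loc}$.

(iii) The measures converge weakly-$*$ to zero. Since $q>N$, the fields with zero mean and $\|DX\|_{L^q(Q)}\le1$ form a relatively compact
subset of $C(\overline Q;\ren)$, and the convergence is uniform on this set.
\end{proof}

Let $M\in\mathcal M$. A \emph{sheet} for $M$ is a nonempty, convex, relatively open subset $\Pi$ of a hyperplane orthogonal to $\nu$,
with $\overline\Pi\subset Q$. We write $|\Pi|$ for its area. Since $M\nu=0$, the expression $M:DX$ contains only derivatives tangential to $\Pi$. Therefore
\begin{equation}\label{rim}
\Sigma_{M,\Pi}(X):=\int_\Pi M:DX\,d\mathcal H^{N-1}=\int_{\partial\Pi}X\cdot Mn_\Pi\,d\mathcal H^{N-2},
\end{equation}
where $\partial\Pi$ is the relative boundary and $n_\Pi$ is the outer conormal. The total variation of the measure on the right is
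bounded independently of $\Pi$. The following lemma is the core of the construction.

\begin{Lemma}\label{brick}
Let $(E,\lambda)$ be admissible, let $\Pi$ be a sheet for $M\in\mathcal M$, and let $t>0$. For small $w>0$ put
$Z=\{y+\tau\nu:\ y\in\Pi,\ 0<\tau<w\}$. There are admissible pairs $(E_w,\lambda)$, with $E_w=E$ outside $Z$, such that as $w\to0$
\begin{enumerate}
\item[(i)] $\|F_{E_w,\lambda}-F_{E,\lambda}-t\,\Sigma_{M,\Pi}\|_*\to0$;
\item[(ii)] $\limsup\|\D(\chi_{E_w}-\chi_E)\|_{L^1}\le C_2\,t\,|\Pi|$, where $C_2=C_2(K)$;
\item[(iii)] $J_\sigma(E_w;Z)\to\infty$ for every $\sigma\in(s,1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In this proof $C$ may depend on everything except $w$ and the auxiliary radius $r$. We introduce two smaller scales,
$$
\ell:=(w/t)^{1/s},\qquad b:=\sqrt{\ell w}.
$$
Then $\ell^{-s}=t/w$, and $b$ is a constant multiple of $w^{(1+s)/(2s)}$. By \eqref{exponent},
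\begin{equation}\label{scales}
\frac\ell b=\frac bw\to0,\qquad w\,b^{-sp}\to0,\qquad\frac{b^{1/p}}w\to0 .
\end{equation}
We divide $Z$ into the open sets
$$
U_1:=\{x\in Z:\ x\cdot n/b\in\Z+(0,\theta)\},\qquad U_2:=\{x\in Z:\ x\cdot n/b\in\Z+(\theta,1)\},
$$
and we define
$$
E_w:=(E\setminus Z)\cup(U_1\cap\ell G_1)\cup(U_2\cap\ell G_2),\qquad v:=\chi_{E_w}-\chi_E .
$$
In case (P) this change is made in $Q$ and repeated periodically.

Let $\Gamma=\partial U_1\cup\partial U_2$ and $d=\dist(\cdot,\Gamma)$. Since $Z$ is convex, $|\mathcal N_r(\partial Z)|\le Cr$ for $r\le1$. Moreover, $\mathcal N_w(Z)$ is
covered by $Cw^{1-N}$ cubes of side $w$, and each of them is within distance $w$ of at most $Cw/b$ of the hyperplanes that separate $U_1$ from $U_2$. Hence
\begin{equation}\label{tube}
|\mathcal N_r(\Gamma)|\le C\,r\,w/b\qquad\hbox{for }0<r\le w .
\end{equation}
We have $d\le b$ in $Z$ and $sp<1$. Summing over dyadic values of $d$, we get
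\begin{equation}\label{dint}
\int_Zd^{-sp}\,dx\le C\,w\,b^{-sp}\to0 .
\end{equation}

\textit{Step 1: the energy.} Let $x\notin Z$ and let $r>0$ be small. If $\dist(x,Z)<r$, then $\D v(x)\le C\dist(x,Z)^{-s}$ by \eqref{local}.
Otherwise $\D v(x)$ is bounded by the convolution of $\chi_Z$ with $|z|^{-N-s}\chi_{\{|z|\ge r\}}$. By Young's inequality,
$$
\|\D v\|_{L^p(\M\setminus Z)}\le Cr^{1/p-s}+Cr^{-s}|Z|^{1/p},
$$
and the same holds with $1$ in place of $p$. Letting $w\to0$ and then $r\to0$,
\begin{equation}\label{outside}
\|\D v\|_{L^p(\M\setminus Z)}+\|\D v\|_{L^1(\M\setminus Z)}\to0 .
\end{equation}
If $x\in U_i$, then $E_w$ and $\ell G_i$ coincide in $B_{d(x)}(x)$. So, in $U_i$,
\begin{equation}\label{inside}
\D(\chi_{E_w}-\chi_{\ell G_i})\le Cd^{-s},\qquad\D v\le\frac tw\,(\D\chi_{G_i})(\cdot/\ell)+\D\chi_E+Cd^{-s}.
\end{equation}
In particular $\D v\in L^p$, and $(E_w,\lambda)$ is admissible for small $w$. Covering $Z$ by period cells,
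$$
\frac tw\int_Z(\D\chi_{G_i})(x/\ell)\,dx\le\frac tw\,\big(w|\Pi|+C\ell\big)\mean{\D\chi_{G_i}} .
$$
Together with \eqref{dint}, \eqref{outside} and $\int_Z\D\chi_E\to0$, this proves (ii). The constant $C_2$ is the maximum over $\mathcal M$ of
$\mean{\D\chi_{G_1}}+\mean{\D\chi_{G_2}}$.

\textit{Step 2: the stress.} We use \eqref{diff} with \eqref{dint}, \eqref{outside} and \eqref{inside}. Since $\|T_E\|_{L^p(Z)}\to0$ and
$\|v\|_{L^p}\to0$, we obtain
\begin{equation}\label{e1}
T_{E_w}-T_E-\lambda vI-\frac tw\sum_{i=1}^2\chi_{U_i}T_{G_i}(\cdot/\ell)\to0\qquad\hbox{in }L^p(\M).
\end{equation}
The fields $T_{G_i}$ are divergence free, because the patterns are stationary. By \eqref{tube}, $|\mathcal N_{C\ell}(\Gamma)|\le C\ell w/b=Cb$. So Lemma \ref{cut} gives
\begin{equation}\label{e2}
\frac tw\Big|\int_{U_i}\big(T_{G_i}(x/\ell)-\mean{T_{G_i}}\big):DX\,dx\Big|\le C\,\frac{b^{1/p}}w\,\|DX\|_{L^q}.
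\end{equation}
Next, let $V(x)=\mean{T_{G_1}}$ if $x\cdot n\in\Z+(0,\theta)$ and $V(x)=\mean{T_{G_2}}$ otherwise. By \eqref{layermatrix}, $\dive V=0$ and
$\mean V=M$. We apply Lemma \ref{cut} in $Z$ at the scale $b$:
\begin{equation}\label{e3}
\frac tw\Big|\sum_{i=1}^2\int_{U_i}\mean{T_{G_i}}:DX\,dx-\int_ZM:DX\,dx\Big|\le C\,\frac{b^{1/p}}w\,\|DX\|_{L^q}.
\end{equation}
Let
$$
\Sigma_w(X):=\frac1w\int_ZM:DX\,dx=\frac1w\int_0^w\Sigma_{M,\Pi+\tau\nu}(X)\,d\tau .
$$
From \eqref{scales}, \eqref{e1}, \eqref{e2}, \eqref{e3} and Lemma \ref{norm} (i), (ii), it follows that
$\|F_{E_w,\lambda}-F_{E,\lambda}-t\Sigma_w\|_*\to0$. On the other hand, $\|\Sigma_w-\Sigma_{M,\Pi}\|_*\to0$ by \eqref{rim} and Lemma \ref{norm} (iii).
This proves (i).

\textit{Step 3: the oscillation.} We have $|U_1|\ge\theta w|\Pi|-Cb$ and $|\mathcal N_{C\ell}(\Gamma)|\le Cb$. Thus, for small $w$, the set $U_1$ contains at least
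$w\ell^{-N}/C$ disjoint period cells of $\ell G_1$. Each of them contributes at least $\ell^{N-\sigma}/C$ to $J_\sigma(E_w;Z)$. The total is at least
$w\ell^{-\sigma}/C=t\ell^{s-\sigma}/C$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
By Lemma \ref{norm} (ii) and the Hahn--Banach theorem, there is $R\in L^p(Q;\R^{N\times N})$ with
$$
F_{E,\lambda}(X)=\int_QR:DX\,dx,\qquad\|R\|_{L^p}=\|F_{E,\lambda}\|_* .
$$
We apply Lemma \ref{positive}. In case (P) we take $\Theta=e_1\otimes e_1$ and $\lambda'=0$, and we notice that
$\int_Q\Theta:DX\,dx=0$ by periodicity. In case (V) we take $\Theta=\chi_EI/(N|E|)$ and $\lambda'=\lambda+c/(N|E|)$.
In both cases we obtain $S\in L^p(Q;\mathcal C_\gamma)$ such that
\begin{equation}\label{cancel}
F_{E,\lambda'}(X)+\int_QS:DX\,dx=0\quad\hbox{for all }X,\qquad\|S\|_{L^p}+|\lambda'-\lambda|\le C\|F_{E,\lambda}\|_* .
\end{equation}

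We now discretize $S$. Take a fine dyadic grid. On each cube of the grid that is compactly contained in $Q$ we replace $S$ by its average, and elsewhere
by zero. The new field $S'$ has values in $\mathcal C_\gamma$, it satisfies $\|S'\|_{L^1}\le\|S\|_{L^p}$, and we can assume
$\|S-S'\|_{L^p}\le\eta/8$. By Theorem \ref{cone}, on each cube $Q'$ of the grid
$$
S'=\sum_{M\in\mathcal M}t_MM,\qquad t_M\ge0 .
$$
Taking traces we see that $\sum t_M\le C(K)|S'|$. Moreover,
$$
\int_{Q'}M:DX\,dx=\int_\R\Sigma_{M,\,Q'\cap\{x\cdot\nu=\tau\}}(X)\,d\tau .
$$
By \eqref{rim} and Lemma \ref{norm} (iii), the Riemann sums of this integral converge in the norm $\|\cdot\|_*$. The
corresponding sums of areas converge to $|Q'|$. Hence there are finitely many $t_j>0$, $M_j\in\mathcal M$ and sheets $\Pi_j$ such that
\begin{equation}\label{finite}
\Big\|F_{E,\lambda'}+\sum_jt_j\Sigma_{M_j,\Pi_j}\Big\|_*\le\frac\eta4,\qquad C_2\sum_jt_j|\Pi_j|\le C(K)\|F_{E,\lambda}\|_*+\frac\eta4 .
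\end{equation}
At the end of this list we add one more sheet, compactly contained in $B$. Its weight is taken so small that \eqref{finite} holds with $\eta/2$ in
place of $\eta/4$.

Finally we start from $(E,\lambda')$ and apply Lemma \ref{brick} to the sheets one after another. Each width is chosen after the previous
set has been fixed, so the sheets are allowed to intersect. If the widths are small enough, parts (i) and (ii) of the lemma and \eqref{finite} give the required
bounds on the defect, the volume and the energy. Part (iii), for the last sheet, gives $J_\sigma(E';B)>\Lambda$.
\end{proof}

\section{Existence of nowhere regular solutions}\label{results}

Both of our main results come from the following iteration.

\begin{Proposition}\label{limit}
Let $(E_0,\lambda_0)$ be admissible, in case \emph{(P)} or \emph{(V)}, and let $\e>0$. Then there is a solution $(E,\lambda)$ of \eqref{prob},
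with $\lambda=0$ in case \emph{(P)}, such that $E$ is nowhere regular in $\Omega$, $E=E_0$ outside $\Omega$, and
$$
|E\triangle E_0|\le\e,\qquad\|\D(\chi_E-\chi_{E_0})\|_{L^1}\le C_1\|F_{E_0,\lambda_0}\|_*+\e .
$$
\end{Proposition}

\begin{proof}
Consider the pairs $(B,\sigma)$, where $B\subset Q$ is a ball with rational center and radius and $\sigma\in(s,1)$ is rational. Let
$\{(B^k,\sigma_k)\}_{k\ge1}$ be a sequence in which each pair appears infinitely many times. We define $(E_k,\lambda_k)$ and $r_k>0$ by induction. Put
$$
\eta_k:=2^{-k}\min\Big\{\frac{\e}{C_1+1},r_1,\dots,r_{k-1}\Big\}.
$$
Let $(E_k,\lambda_k)$ be given by Theorem \ref{step}, applied to $(E_{k-1},\lambda_{k-1})$ with $B^k$, $\sigma_k$, $\eta_k$ and $\Lambda=k$. By Fatou's lemma
$J_\sigma(\cdot\,;B)$ is lower semicontinuous in $L^1$. So we can choose $r_k>0$ such that
\begin{equation}\label{open}
J_{\sigma_k}(E;B^k)>k\qquad\hbox{for every set $E$ with }|E\triangle E_k|\le r_k .
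\end{equation}

The sets $E_k$ converge in measure to a set $E$ with $|E\triangle E_0|\le\e$ and $|E\triangle E_k|\le r_k$ for all $k\ge1$. By \eqref{open}, $E$ is nowhere
regular in $\Omega$. Since $\|F_{E_k,\lambda_k}\|_*\le\eta_k$, we have
$$
\sum_{k\ge1}\Big(\|\D(\chi_{E_k}-\chi_{E_{k-1}})\|_{L^1}+|\lambda_k-\lambda_{k-1}|\Big)\le C_1\|F_{E_0,\lambda_0}\|_*+\e .
$$
Thus $\lambda_k$ converges to some $\lambda$. Fatou's lemma gives the energy estimate in the statement, and also
$\|\D(\chi_E-\chi_{E_k})\|_{L^1}\to0$. In particular $E$ has locally finite $K$-perimeter and, by \eqref{diff}, $T_{E_k}-T_E\to0$ in $L^1(\M)$. Therefore
$$
\int_\M(T_E-\lambda\chi_EI):DX\,dx=\lim_{k\to\infty}F_{E_k,\lambda_k}(X)=0\qquad\hbox{for all }X\in C_c^\infty(\M;\ren).
$$
In case (V) this is \eqref{prob}, by \eqref{first}. In case (P) we apply it to the sum of the translates by $\Z^{N-1}\times\{0\}$ of a
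given field in $C_c^\infty(\ren;\ren)$.
\end{proof}

\subsection{Stationary sets}

Recall that, by Remark \ref{explicit}, there are kernels satisfying \eqref{H} with $a$ real analytic, for all $N\ge2$ and
$s\in(0,1)$. We write $H=\{x_N<0\}$.

\begin{Theorem}\label{main}
Let $N\ge2$, $s\in(0,1)$ and $h>0$, and let $K$ satisfy \eqref{kernel} and \eqref{H}. Let $E_0\subset\ren$ be measurable and $2h$-periodic in
$x_1,\dots,x_{N-1}$. Assume that $\chi_{E_0}$ is constant in $\{x_N>h\}$ and in $\{x_N<-h\}$. Then for every $\e>0$ there is a set $E$, with the same
periods, such that
\begin{enumerate}
\item[(i)] $E$ has locally finite $K$-perimeter and is stationary in $\ren$;
\item[(ii)] $E=E_0$ in $\{|x_N|>h\}$, and $|(E\triangle E_0)\cap(-h,h)^N|\le\e$;
\item[(iii)] $E$ is nowhere regular in $\{|x_N|<h\}$, so that $\partial E=\{|x_N|\le h\}$.
\end{enumerate}
If $E_0=\emptyset$ or $E_0=H$, we can also obtain
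\begin{equation}\label{close}
\int_{(-h,h)^{N-1}\times\R}\D(\chi_E-\chi_{E_0})\,dx\le\e .
\end{equation}
\end{Theorem}

\begin{proof}
By scaling we can assume $h=\frac12$. We change $E_0$ in a subset of $\Omega$ of measure at most $\e/2$, in such a way that $E_0\cap Q$ becomes a finite union of
boxes and $\partial E_0$ stays away from $\{|x_N|=\frac12\}$. Then $(E_0,0)$ is admissible in case (P), and Proposition \ref{limit} gives (i), (ii) and (iii).
If $E_0=\emptyset$ or $E_0=H$ no change is needed, and $F_{E_0,0}=0$ by Lemma \ref{reflection}. So \eqref{close} follows from the same proposition.
\end{proof}

\begin{Corollary}\label{cor}
Let $K$ be as in Theorem \ref{main} and let $\e\in(0,1)$.
\begin{enumerate}
\item[(i)] There is a stationary set $E$, nowhere regular in $\{|x_N|<\e\}$, such that
$$
\{x_N<-\e\}\subset E\subset\{x_N<\e\}
$$
and $|P_K(E;B_r)-P_K(H;B_r)|\le\e\,r^{N-1}$ for all $r\ge1$.
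\item[(ii)] There is a stationary set $E\subset\{|x_N|<1\}$ with $B_1\subset\partial E$ and
$$
|E\cap B_1|+P_K(E;B_1)\le\e .
$$
\item[(iii)] Every measurable subset of $\ren$ is a limit in $L^1_{loc}$ of stationary sets.
\item[(iv)] There are stationary sets, with locally equibounded $K$-perimeters, that converge in $L^1_{loc}$ to a smooth set which is not stationary.
\end{enumerate}
\end{Corollary}

\begin{proof}
We have $|P_K(E;B_r)-P_K(E_0;B_r)|\le C\int_{B_r}\D(\chi_E-\chi_{E_0})$, and $B_r$ meets at most $C(1+r/h)^{N-1}$ period cells.
So (i) follows from Theorem \ref{main} with $E_0=H$, $h=\e$ and a small enough tolerance in \eqref{close}. In the same way, (ii) follows
with $E_0=\emptyset$ and $h=1$.

For (iii), we intersect the given set with $(-h,h)^N$, repeat it periodically in $x_1,\dots,x_{N-1}$, and apply the theorem with $\e=1/h$ and $h\to\infty$.

For (iv), let $E_0$ be the union of the balls of radius $\frac14$ centered at the points of $\Z^{N-1}\times\{0\}$. It is a proper subset of its tangent half-space
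at $\frac14e_N$. Hence its nonlocal mean curvature is positive at that point, and $E_0$ is not stationary. We apply Proposition \ref{limit} and let $\e\to0$.
\end{proof}

By (i), a stationary set can be arbitrarily flat, and have almost the energy of a half-space, without having a single regular boundary point.
By (ii), there are no density estimates, and a nontrivial stationary set can lie in a slab.

\begin{remark}\label{necessary}
Part (ii) requires a definite amount of anisotropy. Let $K$ be any kernel \eqref{kernel}, and let $E\subset\Omega$ be a stationary set in case (P).
Then $T_E\in L^1(\M)$. Testing with $x_Ne_N$, cut off at infinity, we get $\int_\M(T_E)_{NN}=0$. The computation in Lemma \ref{fourier} turns this into
$$
\sum_{\xi'\in2\pi\Z^{N-1}}\int_\R\big(m(\xi)-\xi_N\partial_Nm(\xi)\big)\,|\widehat{\chi_E}(\xi',\xi_N)|^2\,d\xi_N=0 .
$$
Thus $E=\emptyset$ if $\xi_N\partial_Nm(\xi)<m(\xi)$ for all $\xi\ne0$. This holds for $a\equiv1$ and for all $a$ close to $1$ in $C^1$.
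\end{remark}

\subsection{The problem with a volume constraint}

A solution of \eqref{prob} is a critical point of $P_K$ along every smooth, compactly supported deformation that preserves its volume.

\begin{Theorem}\label{volume}
Let $K$ be as in Theorem \ref{main}, and let $E_0\subset Q$ be measurable with $|E_0|>\frac12$. For every $\e>0$ there are $\lambda>0$ and a set $E\subset Q$ of finite
$K$-perimeter that solves \eqref{prob}, is nowhere regular in $Q$, and satisfies $|E\triangle E_0|\le\e$. In particular $\partial E=\overline Q$.
\end{Theorem}

\begin{proof}
We can assume $\e<|E_0|-\frac12$. We approximate $E_0$, with error at most $\e/2$, by a finite union of boxes compactly contained in $Q$. Then we apply
Proposition \ref{limit} in case (V), with $\lambda_0=0$ and tolerance $\e/2$. To find the sign of $\lambda$, we test \eqref{prob} with a field equal to $x$ near $\overline Q$. Its flow dilates $E$, so
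$(N-s)P_K(E;B)=\lambda N|E|$ for any ball $B\supset\overline Q$. Hence $\lambda>0$.
\end{proof}

\begin{remark}
Condition \eqref{H} describes strongly anisotropic kernels, and we have not tried to optimize it. We do not know how to
characterize the kernels \eqref{kernel} that admit nowhere regular stationary sets.
\end{remark}

\end{document}
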